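\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title{On the relative Gromov-Witten theory of divisors with vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be a nonsingular divisor of even dimension in a nonsingular projective variety $X$, for example a fiber of a threefold fibered over a curve. We prove that every vanishing cycle of $D$ gives an explicit vertex operator which annihilates the relative Gromov-Witten partition function of $(X,D)$. This holds in all genera and curve classes, with arbitrary descendants (Theorem \ref{thm:screening}). It promotes invariance under monodromy to invariance under a Lie algebra.

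When the monodromy is large, as it is for every very ample $D$ with infinite monodromy, we solve these equations. The vanishing cohomology then enters only through the Virasoro vacuum module whose central charge is its rank $N$ (Theorem \ref{thm:virasoro}). As an application, we prove that its entire contribution to the gluing formula is given by the universal series (Theorem \ref{thm:gluing})
$$\det(1-KB\,KB')^{-N/2},$$
where $B$, $B'$ are Grunsky matrices and $K=\operatorname{diag}(1,2,3,\dots)$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a nonsingular complex projective variety, and let $D\subset X$ be a nonsingular divisor, possibly disconnected, of dimension $n=2m\geq2$. Cohomology has complex coefficients, and $(\ ,\ )$ is the Poincar\'e pairing of $D$.

\begin{defn}
Let $\gamma=\sum_{j\geq0}\gamma_j\psi^j$ with $\gamma_j\in H^*(X)$, and $p_k\in H^*(D)$ for $k\geq1$, be formal variables. The \textbf{partition function} of $(X,D)$ is
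$$Z^{X/D}(\gamma,p)=\exp\sum\frac{u^{2h-2}q^\beta}{l!\,\ell!}
\big\langle\gamma^{\,l}\,\big|\,(k_1,p_{k_1}),\dots,(k_\ell,p_{k_\ell})\big\rangle_{h,\beta}.$$
The bracket is the connected relative invariant of genus $h$ and class $\beta$, with $l$ interior markings and $\ell$ ordered relative markings of contact orders $k_i$. Unmarked constant maps are omitted, and $p_k$ has \textbf{weight} $k$.
\end{defn}

These series are the input of the gluing formula \cite{Li}. When $D$ is a union of fibers of a threefold over a curve, gluing defines a TQFT. Bryan and Pandharipande used it to solve the theory of local curves \cite{BP}. Gholampour used it to compute the section class invariants of $\PP^2$-bundles, where the states form the three dimensional space $H^*(\PP^2)$ \cite{Gh}.

Every projective threefold is fibered over a curve after the base locus of a Lefschetz pencil is blown up. But then there are singular fibers, and most of the cohomology of a smooth fiber is usually spanned by vanishing cycles. These classes are a well known obstacle to using the gluing formula. Maulik and Pandharipande express relative invariants by a triangular system whose coefficients involve the full Gromov-Witten theory of $D$ \cite{MP}. The constraint which has been available without knowing that theory is monodromy invariance, used in \cite{Hu,ABPZ,MR}. We show that a singular fiber imposes a much stronger constraint.

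\begin{defn}\label{defn:vanishing}
Let $\mathcal X$ be a smooth projective family over a nonsingular curve, and let $\mathcal D\subset\mathcal X$ be a nonsingular divisor, flat over the curve. Suppose that the only singularity of the fiber $D_0$ is an ordinary double point. A nearby fiber then carries the class $\alpha\in H^n(D_t)$ of a vanishing sphere, with $(\alpha,\alpha)=2(-1)^m$. A \textbf{vanishing cycle} of $(X,D)$ is a class obtained from such a triple $(X_t,D_t,\alpha)$ by deformation through nonsingular pairs. We call $a=(\sqrt{-1})^m\alpha$ a \textbf{root}, so that $(a,a)=2$.
\end{defn}

For $a\in H^n(D)$, let $\partial_{k,a}$ be the derivative with respect to $p_k$ in the direction $a$. The \textbf{screening operator} of $a$ is
$$E_a=\Res_z\ \exp\Big(\frac1u\sum_{k\geq1}\frac{(p_k,a)}{k}z^k\Big)\exp\Big(-u\sum_{k\geq1}z^{-k}\partial_{k,a}\Big),$$
where $\Res_z$ is the coefficient of $z^{-1}$. Our main result is the following.

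\begin{thm}\label{thm:screening}
For every root $a$ of $(X,D)$,
$$E_a\,Z^{X/D}(\gamma,p)=0.$$
\end{thm}

\begin{rem}
The operators $E_{\pm a}$ are the raising and lowering operators of $\mathfrak{sl}_2$ in the Frenkel-Kac construction \cite{FK}. So the theorem says that $Z^{X/D}$ is $\mathfrak{sl}_2$-invariant, whereas monodromy gives only invariance under the Weyl group. If $D$ is a union of smooth fibers of a Lefschetz fibration, the theorem applies to each fiber separately.

The first equation which does not follow from monodromy is
\begin{equation}\label{equ:first}
\big\langle\cdots(1,\alpha)(3,\alpha)\big\rangle^\bullet_h-\big\langle\cdots(2,\alpha)^2\big\rangle^\bullet_h
=\frac{(-1)^m}{12}\big\langle\cdots(1,\alpha)^4\big\rangle^\bullet_{h-1}.
\end{equation}
Here $\bullet$ allows disconnected domains. The dots stand for any descendants and any relative conditions with classes orthogonal to $\alpha$.
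\end{rem}

\begin{defn}
A nonzero nondegenerate subspace $V\subset H^n(D)$ has \textbf{large monodromy} if the roots in $V$ are Zariski dense in the quadric $\{a\in V:(a,a)=2\}$.
\end{defn}

Suppose that $D$ is very ample and $V=\ker(H^n(D)\to H^{n+2}(X))\neq0$. By Deligne \cite[\S4.4]{De}, the monodromy group is either Zariski dense in $O(V)$ or a finite Weyl group of type $ADE$. In the first case $V$ has large monodromy. The second case is treated in Appendix \ref{app:special}.

Define the \textbf{Grunsky coefficients} $B_{kl}\in\mathbb Q[b_2,b_3,\dots]$ by
\begin{equation}\label{equ:grunsky}
\sum_{k,l\geq1}B_{kl}z^{-k}w^{-l}=\log\Big(1+\sum_{k,l\geq1}b_{k+l}z^{-k}w^{-l}\Big).
\end{equation}
Write $p_k=p_k^V+p_k^\perp$ according to $H^*(D)=V\oplus V^\perp$, and define polynomials $g_\rho$ by
\begin{equation}\label{equ:G}
G=\exp\Big(\frac1{2u^2}\sum_{k,l\geq1}B_{kl}\,(p^V_k,p^V_l)\Big)=\sum_\rho g_\rho(p^V)\,b_\rho .
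\end{equation}
Here $\rho$ runs over the partitions with all parts at least $2$, and $b_\rho=\prod_ib_{\rho_i}$.

\begin{thm}\label{thm:virasoro}
If $V$ has large monodromy, then there are unique series $Z_\rho$ such that
$$Z^{X/D}(\gamma,p)=\sum_\rho Z_\rho(\gamma,p^\perp)\,g_\rho(p^V).$$
They are determined by the invariants in which the only class from $V$ is one fixed vanishing cycle.
\end{thm}

The $g_\rho$ form a basis of the Virasoro vacuum module of central charge $N=\dim V$ (Remark \ref{rem:virasoro}). Their number in a given weight does not depend on $N$. In weight $10$ there are $12$ of them, while monodromy invariance leaves $35$ unknowns when $N\geq2$.

Now suppose that $X$ degenerates, with nonsingular total space, to a transverse union $X_1\cup_DX_2$. For insertions and curve classes taken in the total space, the formula of \cite{Li} reads $Z^X=\langle Z^{X_1/D},Z^{X_2/D}\rangle$. Here $\langle\ ,\ \rangle$ is the Fock space pairing, in which multiplication by $(p_k,\delta)$ is adjoint to $u^2k\,\partial_{k,\delta}$, with the usual signs for odd classes.

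\begin{thm}\label{thm:gluing}
Let $V\subset H^n(D)$ have dimension $N$ and large monodromy for both $(X_1,D)$ and $(X_2,D)$. Then
$$Z^X=\sum_{\rho,\sigma}W_{\rho\sigma}(N)\,\big\langle Z^{X_1/D}_\rho,Z^{X_2/D}_\sigma\big\rangle,$$
where the pairings involve $V^\perp$ only, and
$$\sum_{\rho,\sigma}W_{\rho\sigma}(N)\,b_\rho b'_\sigma=\det\big(1-KB(b)\,KB(b')\big)^{-N/2},\quad K=\operatorname{diag}(1,2,\dots).$$
\end{thm}

This applies with $N=21$ to the degeneration of the quintic threefold into a quartic threefold and a blowup of $\PP^3$, which meet along a $K3$ surface. We do not evaluate the series $Z_\rho$, which depend on the pair, and we do not treat divisors of odd dimension.

\begin{rem}
If $X$ is a curve and $D$ consists of two points, the screening equation becomes the bilinear identity of the KP hierarchy. Its role in counting covers of curves is due to Okounkov \cite{Ok} and Okounkov-Pandharipande \cite{OP}. We reduce Theorem \ref{thm:screening} to curves by a torus action with opposite weights near the double point, in the spirit of the anti-diagonal action of \cite{BP}. Vertex operators attached to vanishing cycles also appear, on the mirror side, in singularity theory \cite{GM}. The Virasoro algebra above acts only on the relative variables, and is different from the one in the relative Virasoro constraints of \cite{GWY}.
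\end{rem}

\subsection*{Plan of the paper}
Section \ref{sec:roots} replaces relative invariants by orbifold invariants and states the results that we quote. Section \ref{sec:calc} proves the screening equation for an orbifold line by gluing, and then for a quadric in projective space by localization. Section \ref{sec:proof1} deduces Theorem \ref{thm:screening}. Section \ref{sec:proof2} solves the equations and proves Theorem \ref{thm:virasoro}. Appendix \ref{app:gluing} proves Theorem \ref{thm:gluing}, and Appendix \ref{app:special} works out some special cases.

\section{Relative invariants and root stacks}\label{sec:roots}

For a projective orbifold $\cY$ with inertia stack $I\cY$, let $Z^\cY(\theta)$ be the disconnected partition function with descendant insertion $\theta=\sum\theta_j\psi^j$, where $\theta_j\in H^*(I\cY)$. The $\psi$ classes are those of the coarse curve.

Let $X_r$ be the $r$-th root stack of $X$ along $D$. It has twisted sectors of ages $k/r$ for $0<k<r$, each with cohomology $H^*(D)$. We write $\delta_{[k]}$ for a class $\delta\in H^*(D)$ placed in the sector of age $k/r$.

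\begin{thm}[Tseng-You {\cite[Theorem 1.5]{TY}}]\label{thm:TY}
Let $k_1+\dots+k_\ell=D\cdot\beta$. For large $r$, the invariant of $X_r$ of genus $h$ and class $\beta$, with given descendants from $X$ and with insertions $(\delta_i)_{[k_i]}$, is a polynomial in $r$. Its constant term is the invariant of $(X,D)$ with the same descendants and relative conditions $(k_i,\delta_i)$.
\end{thm}

\begin{thm}[Abramovich-Fantechi {\cite[Theorem 0.4.1]{AF}}]\label{thm:AF}
Let $\cY$ degenerate, with nonsingular total space, to a transverse union $\cY_1\cup_\cH\cY_2$. For insertions and curve classes taken in the total space,
$$Z^\cY(\theta)=\sum_\nu\kappa_\nu\,u^{2\ell(\nu)}Z_\nu^{\cY_1/\cH}(\theta)\,Z_{\nu^\vee}^{\cY_2/\cH}(\theta).$$
Here $\nu$ is a multiset of $\ell(\nu)$ pairs, each made of a contact order and a basis element of $H^*(I\cH)$. The condition $\nu^\vee$ is dual to $\nu$, and $\kappa_\nu$ is a nonzero constant.
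\end{thm}

Let $s_k$ be a variable of weight $k$. On the line $p_k=s_ka$, the operator $E_a$ becomes
$$E=\Res_z\ \exp\Big(\frac2u\sum_k\frac{s_k}kz^k\Big)\exp\Big(-u\sum_kz^{-k}\frac\partial{\partial s_k}\Big).$$
It lowers the weight by one, and it is unchanged when $u$ and all the $s_k$ are multiplied by the same scalar.

\begin{defn}
Fix $r$. A series in $s_1,\dots,s_{r-1}$ is a \textbf{singlet} if $E$ annihilates its homogeneous parts of weight less than $r$. Any other variables are treated as coefficients.
\end{defn}

This is a linear condition, and it is preserved by operators which act only on the other variables.

Let $\cC$ be the $r$-th root stack of $\PP^1$ at one point, and write $s=\sum_{k<r}s_k1_{[k]}$.

\begin{thm}[Milanov-Tseng, Johnson]\label{thm:KP}
For every $\theta$, the product $Z^\cC(\theta+s)\,Z^\cC(\theta-s)$ is a singlet.
\end{thm}

Let us explain how this form follows from the literature. The equivariant partition function of $\cC$ is a tau function of the 2-Toda hierarchy \cite[Theorem 1.2]{MT}, \cite{Jo}. (The first reference works with Givental's formula, which is proved for such orbifolds in \cite{Zo}.) In particular it is a KP tau function in the first set of times $y_k$. The linear change of variables in that theorem gives $\partial/\partial s_k=k^{-1}\partial/\partial y_k$ for $k<r$. The KP bilinear identity is
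$$\Res_z\ e^{\sum_k(y_k-y'_k)z^k/u}\ \tau\big(y_k-uz^{-k}/k\big)\,\tau\big(y'_k+uz^{-k}/k\big)=0 .$$
With $y_k-y_k'=2s_k/k$, its terms of low weight give the equivariant form of the theorem. We then set the equivariant parameters to zero.

\section{Calculations}\label{sec:calc}

Throughout this section $r$ is fixed. Consider the quadric
$$Q=\Big\{\sum_{i=1}^mx_iy_i+z_1^2-z_0^2=0\Big\}\subset\PP^{2m+1}.$$
The line $L=\{x_i=y_i=0\text{ for all }i\}$ meets $Q$ in two points $o_+$ and $o_-$, which are exchanged by the involution $\iota:z_0\mapsto-z_0$. Let $\cP$ be the $r$-th root stack of $\PP^{2m+1}$ along $Q$, and let $\cL\subset\cP$ be the root stack of $L$ at $o_\pm$.

\subsection{Calculations via gluing techniques}

The space $H^*(I\cL)$ has the basis $1$, $\omega$, $1^\pm_{[k]}$, where $\omega$ is the class of a general point. We call an insertion \textbf{symmetric} if it is a combination of descendants of the $\iota$-invariant classes $1$, $\omega$ and $1^+_{[k]}+1^-_{[k]}$. Put
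$$\bar s=\sum_{k<r}s_k\big(1^+_{[k]}-1^-_{[k]}\big).$$

\begin{lem}\label{lem:line}
For symmetric $\eta$, the series $Z^\cL(\eta+\bar s)$ is a singlet.
\end{lem}

\begin{proof}
Let $\theta$ be a general insertion on $\cC$, and let $\theta^1$ be its part consisting of descendants of the untwisted class $1$. We work over the complete local ring $\Lambda=\C((u))[[\theta]]$. The degree $d$ theory of a curve relative to a nonstacky point takes values in a free $\Lambda$-module $\mathcal F_d$. The Schur functions of the partitions $\lambda$ of $d$ give a basis which is orthonormal for the gluing pairing.

We use three pieces. Let $v(\theta)\in\mathcal F_d$ be the partition function of $\cC$ relative to a point. Let $w(\theta^1)\in\mathcal F_d$ be that of $\PP^1$ relative to a point. Let $A(x)$ be the operator on $\mathcal F_d$ given by $\PP^1$ relative to two points, with insertion $\theta^1+x$, where $x=\sum_jx_j\omega\psi^j$.

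The operator $A(x)$ is self-adjoint, and gluing gives $A(x)A(x')=A(x+x')$. At $\theta=0$, the GW/Hurwitz correspondence \cite{OP} says that $A(x)$ is diagonal in the Schur basis, with eigenvalues
$$\exp\sum_j\frac{u^jx_j\,\mathbf p_{j+1}(\lambda)}{(j+1)!}.$$
Up to an additive constant independent of $\lambda$,
$$\mathbf p_k(\lambda)=\sum_i\big((\lambda_i-i+\tfrac12)^k-(-i+\tfrac12)^k\big).$$
It follows that $A(x)=\exp\sum x_jA_j$ for commuting self-adjoint operators $A_j$, whose joint spectrum is simple modulo the maximal ideal. So the Schur basis lifts to an orthonormal eigenbasis over $\Lambda$. This basis and the eigenvalues $\pi_j(\lambda)$ of $A_j$ depend only on $\theta^1$.

Let $v_\lambda(\theta)$ and $w_\lambda$ be the coordinates of $v$ and $w$ in this basis. Each $w_\lambda$ is a unit, since at $\theta=0$ it is a nonzero multiple of $\dim\lambda$. Gluing the three pieces gives
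$$Z^\cC(\theta+x)=\sum_\lambda q^{|\lambda|}\,v_\lambda(\theta)\,w_\lambda\,e^{\sum_jx_j\pi_j(\lambda)}.$$
By Theorem \ref{thm:KP}, the following finite sum is a singlet for each $\lambda$:
\begin{equation}\label{equ:pairs}
\sum_{|\mu|+|\nu|=2|\lambda|}w_\mu w_\nu\,e^{\sum_jx_j(\pi_j(\mu)+\pi_j(\nu))}\,v_\mu(\theta+s)\,v_\nu(\theta-s).
\end{equation}

Suppose that $\mathbf p_k(\mu)+\mathbf p_k(\nu)=2\mathbf p_k(\lambda)$ for all $k\geq1$. Let $\chi_\lambda$ be the indicator function of the set $\{\lambda_i-i+\frac12\}$. Then $\chi_\mu+\chi_\nu-2\chi_\lambda$ is a finitely supported function on $\mathbb Z+\frac12$ whose positive moments all vanish. So it is zero, and $\mu=\nu=\lambda$.

Hence for each $(\mu,\nu)\neq(\lambda,\lambda)$ there is a $j$ for which $2\pi_j(\lambda)-\pi_j(\mu)-\pi_j(\nu)$ is a unit. Apply the product of the corresponding operators $\partial/\partial x_j-\pi_j(\mu)-\pi_j(\nu)$ to (\ref{equ:pairs}). Only the term $(\lambda,\lambda)$ survives. Therefore $v_\lambda(\theta+s)v_\lambda(\theta-s)$ is a singlet.

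Finally, degenerate $\cL$ to two copies of $\cC$ glued at nonstacky points, and let $\omega$ specialize to $\omega/2$ on each copy. A symmetric $\eta$ then gives the same insertion $\theta$ on both copies, and
$$Z^\cL(\eta+\bar s)=\sum_\lambda q^{|\lambda|}\,v_\lambda(\theta+s)\,v_\lambda(\theta-s).$$
This proves the lemma.
\end{proof}

\subsection{Calculations via localization}

Let $\mathbb T=(\C^*)^m$ act with weights $t_i$ on $x_i$ and $-t_i$ on $y_i$, and trivially on $z_0,z_1$. Both $\mathbb T$ and $\iota$ preserve the equation of $Q$, so they act on $\cP$, and the two actions commute. The fixed locus of $\mathbb T$ in $\PP^{2m+1}$ consists of $L$ and the $2m$ coordinate points $e_i^\pm$. The points $e_i^\pm$ lie on $Q$ and are fixed by $\iota$.

The normal bundle $\mathcal N$ of $\cL$ is a sum of $2m$ copies of $\mathcal O_L(1)$, with weights $\pm t_i$. Its equivariant Euler class is $c^2$, where
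$$c=(\sqrt{-1})^m\,t_1\cdots t_m .$$
Let $Z^{\cL,\mathcal N}$ be the partition function of $\cL$ with the class $e(-R^\bullet\pi_*f^*\mathcal N)$ inserted.

\begin{lem}\label{lem:twisted}
For symmetric $\eta$, the series $Z^{\cL,\mathcal N}(\eta+c\bar s)$ is a singlet.
\end{lem}

\begin{proof}
First replace $\mathcal N$ by the trivial bundle $\mathcal N_0$ with the same weights. By Mumford's relation, $e(-R^\bullet\pi_*f^*\mathcal N_0)=c^{2h-2}$ for connected curves of genus $h$. So this twist replaces $u$ by $cu$. As $E$ is unchanged by $(u,s)\mapsto(cu,cs)$, the claim for $\mathcal N_0$ is Lemma \ref{lem:line}.

The remaining twist is by multiplicative classes of $R^\bullet\pi_*f^*(\mathcal O_L(1)-\mathcal O)$. By the orbifold quantum Riemann-Roch theorem \cite[Theorem 4.2.1]{Ts}, it acts, up to rescaling $q$ and a factor independent of the insertions, by quantized multiplication operators. On each sector, these operators are linear in the Chern characters of the isotropy eigenbundles. The class $\mathcal O_L(1)-\mathcal O$ is pulled back from $L$ and restricts to zero on every twisted sector. So the operators involve only the descendant variables of $1$ and $\omega$, and they preserve singlets.
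\end{proof}

The primitive cohomology of $Q$ is a line, on which $\iota$ acts by $-1$. Let $a$ be a generator with $(a,a)=2$, and put $sa=\sum_{k<r}s_ka_{[k]}$. We call an insertion on $\cP$ \textbf{ambient} if its classes on every sector are polynomials in the hyperplane class.

\begin{prop}\label{prop:quadric}
For ambient $\theta$, the series $Z^\cP(\theta+sa)$ is a singlet.
\end{prop}

\begin{proof}
Choose $\mathbb T$-equivariant lifts with $\iota^*\theta=\theta$ and $\iota^*a=-a$. Equivariant invariants are polynomials in the $t_i$, so it is enough to prove the equivariant statement. Since $\iota$ fixes $e_i^\pm$, the class $a$ restricts to zero there. Its restrictions to $o_\pm$ are opposite, and localization of $(a,a)=2$ shows that their square is $c^2$. Lemma \ref{lem:twisted} holds for either sign of $c$, so we may assume
$$a|_{o_\pm}=\pm c .$$
We apply virtual localization \cite{GP}.

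\medskip\noindent\emph{Step 1: cutting the domain.}
Let $f:C\to\cP$ be a fixed map, so that a finite cover of $\mathbb T$ acts on $C$. Write $C=C'\cup C''$, where $C'$ is the union of the components mapped into $\cL$ and $C''$ is the union of the others. The torus acts trivially on $C'$, and nontrivially on every component of $C''$ which meets $C'$. So the smoothing parameters of the nodes $C'\cap C''$ have nonzero weights. These nodes, and the decomposition of $C$, therefore persist in families of fixed maps.

Order these nodes, say $1,\dots,v$, and regard them as markings of $C'$ and $C''$. By the normalization sequence, the virtual class of the fixed locus is obtained from those for $C'$ and $C''$ by imposing the diagonal of $I\cL$ at each node. The virtual class for $C'$ is that of the space of stable maps to $\cL$. The inverse Euler class of the virtual normal bundle is the product of $e(-R^\bullet\pi_*f^*\mathcal N)$ for $C'$, a class depending only on $C''$, and a factor
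$$\frac{\kappa_j\,c^2}{w_j-\psi_j}$$
for each node. Here $w_j$ is the equivariant class of the tangent line of $C''$, and $\psi_j$ is the cotangent class of $C'$. The constant $\kappa_j$ depends only on the age of the node.

Fix $v$, the degree and genus of $C''$, and the insertions lying on $C''$. Push forward all the factors that involve $C''$ by the evaluation maps at the $v$ nodes. We obtain a class
$$\Gamma\in H^*(I\cL)^{\otimes v}\otimes\C(t_1,\dots,t_m)[[\psi_1,\dots,\psi_v]].$$
The corresponding contribution is a twisted invariant of $\cL$ with $\Gamma$ inserted at $v$ additional markings. We will not need to compute $\Gamma$.

\medskip\noindent\emph{Step 2: flipping a leg.}
Call a component $R$ of $C''$ a \textbf{leg} if it contains a twisted marking $\xi$ of $C''$ which maps to $o_+$ or $o_-$. The marking $\xi$ may be one of the $v$ nodes or an original marking. An invariant irreducible curve which meets $L$ and differs from $L$ is a line from a point of $L$ to some $e=e_i^\pm$. So $R$ covers the line from $o_\pm$ to $e$. It has exactly two fixed points, namely $\xi$ and a point $\xi'$ over $e$. It cannot move, because a twisted marking must stay on $Q$.

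Suppose that $\xi'$ is a node. The tangent weight of $R$ at $\xi'$ is a positive multiple of a tangent weight of $\PP^{2m+1}$ at $e$. The weight of the other branch is zero or is also such a multiple. All the tangent weights at $e$ lie in an open half space: at $e_i^+$, for instance, they are $-t_i$, $-2t_i$ and $\pm t_j-t_i$ for $j\neq i$. Hence the smoothing parameter of $\xi'$ has nonzero weight, and this node also persists.

The targets of the evaluation maps at $\xi$ and $\xi'$ have the cohomology of a point. So the contribution of $R$ splits off as a scalar factor, and the rest of $C''$ sees only the sector and the tangent weight at $\xi'$. Now replace $f|_R$ by $\iota\circ f|_R$ and keep the rest of $C''$. This is possible because $\iota$ fixes $e$ and acts trivially on its isotropy group. Since $\iota$ commutes with $\mathbb T$, the scalar factor, the sector at $\xi'$ and the tangent weights are unchanged. The only effect of this \textbf{flip} is to move $\xi$ from $o_\pm$ to $o_\mp$, with the same age.

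\medskip\noindent\emph{Step 3: conclusion.}
Suppose that a marking with insertion $a_{[k]}$ lies on $C''$. It contributes zero unless it maps to $o_\pm$, and then it lies on a leg. Flipping this leg changes the sign of the contribution. So $\Gamma=0$, and we may assume that all the insertions $a_{[k]}$ lie on $C'$. There $sa$ restricts to $c\bar s$, and $\theta$ restricts to a symmetric insertion.

Flipping the leg at the $j$-th node shows that $\Gamma$ is invariant under $\iota$ acting on the $j$-th tensor factor alone. If that node is untwisted there is nothing to prove, since $\iota$ acts trivially on $H^*(L)$. So $\Gamma$ is a sum of products of symmetric insertions.

It follows that each coefficient of $Z^\cP(\theta+sa)$ with respect to $q$ and $\theta$ is a linear combination, with coefficients independent of $s$, of the coefficients of $Z^{\cL,\mathcal N}(\eta+c\bar s)$ with respect to $q$ and the symmetric insertion $\eta$. The combination is finite for each power of $u$ and each weight. Lemma \ref{lem:twisted} completes the proof.
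\end{proof}

\section{Proof of Theorem \ref{thm:screening}}\label{sec:proof1}

We first make Proposition \ref{prop:quadric} relative to the hyperplane $H=\{z_0=0\}$, by a variant of the triangularity argument of \cite{MP}. Let $\cH\subset\cP$ be the root stack of $H$ along $H\cap Q$.

\begin{prop}\label{prop:relative}
Let $\theta$ be a combination of descendants of the unit classes of the sectors of $\cP$. Then $Z_\nu^{\cP/\cH}(\theta+sa)$ is a singlet for every relative condition $\nu$.
\end{prop}

\begin{proof}
Degenerate $\cP$ to the normal cone of $\cH$. The special fiber is $\cP\cup_\cH\mathcal B$, where $\mathcal B$ is a $\PP^1$-bundle over $\cH$. Since $\cH$ is pulled back from $H$, all contact orders are integers.

Let $\zeta$ be a general descendant insertion with classes in $H^*(I\cH)$, and let $i_*\zeta$ be its pushforward to $\cP$. The quadric $H\cap Q$ has odd dimension, so its cohomology is generated by the hyperplane class. Hence $i_*\zeta$ is ambient. Extend it over the family with support on the proper transform of $\cH\times\mathbb A^1$, so that it specializes to $\mathcal B$. Extend $\theta$ and $a$ by pullback. The class $a$ vanishes on $H\cap Q$, and therefore on $\mathcal B$. Theorem \ref{thm:AF} gives
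$$Z^\cP(\theta+i_*\zeta+sa)=\sum_\nu\kappa_\nu u^{2\ell(\nu)}\,Z_\nu^{\cP/\cH}(\theta+sa)\,Z_{\nu^\vee}^{\mathcal B/\cH}(\theta+i_*\zeta).$$

Apply $E$ to the part of some weight $d<r$. The left side vanishes by Proposition \ref{prop:quadric}. Suppose that the result for some $Z_\nu^{\cP/\cH}$ is nonzero. Take the lowest power of $q$ at which this happens, and then a monomial in $\theta$ of lowest degree. Extracting coefficients, we obtain a nontrivial linear relation over $\C((u))$ among the series $M_\nu(\zeta)$, where $M_\nu(\zeta)$ is the part of $Z_\nu^{\mathcal B/\cH}(i_*\zeta)$ in fiber classes. It remains to show that the $M_\nu$ are linearly independent.

Let $F_{j,\delta}(\zeta)$ be the series of connected genus $0$ fiber class invariants of $\mathcal B$ with the single relative condition $(j,\delta)$. Its linear term is computed on the space of genus $0$, degree $j$ maps to a fiber, totally ramified at the relative point and with one interior marking. This space has dimension $j$, and $\int\psi^{j-1}\operatorname{ev}^*\omega=1/j!$ on it \cite{OP}. So the coefficient of an insertion $\delta'\psi^l$ in $F_{j,\delta}$ is zero for $l<j-1$. For $l=j-1$ it is a nonzero multiple of the orbifold pairing of $\delta$ and $\delta'$. The $F_{j,\delta}$ therefore have linearly independent differentials at $\zeta=0$, and so they are algebraically independent.

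After division by the contribution $M_\emptyset$ of components without relative markings, the lowest power of $u$ in $M_\nu$ comes from domains with one rational component for each part of $\nu$:
$$u^{2\ell(\nu)}M_\nu/M_\emptyset=\prod_{(j,\delta)\in\nu}F_{j,\delta}+O(u).$$
These leading terms are distinct monomials in algebraically independent series. Hence the $M_\nu$ are linearly independent over $\C((u))$.
\end{proof}

We now prove the theorem. By deformation invariance, we may assume that $(X,D)$ is a nearby fiber of a family $(\mathcal X,\mathcal D)$ as in Definition \ref{defn:vanishing}. Near the double point there are analytic coordinates in which $\mathcal D$ is given by
$$\xi_1^2+\dots+\xi_{n+1}^2=t,$$
where $t$ is a coordinate on the base. Make the base change $t=z_0^2$, and blow up the double point in the total space. The new special fiber is
$$Y\cup_H\PP^{n+1},$$
where $Y$ is the blowup of $X_0$ at the point. The proper transform $\mathcal D'$ of $\mathcal D$ is nonsingular and has normal crossings with the special fiber. It meets $\PP^{n+1}$ in the quadric $\sum\xi_i^2=z_0^2$, which we identify with $Q$. The $r$-th root stack along $\mathcal D'$ is therefore a degeneration of $X_r$ to $\cY\cup_\cH\cP$, where $\cY$ is a root stack of $Y$.

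Next we extend the insertions over a disc in the base. Write $p_k=p_k'+s_ka$ with $(p'_k,a)=0$. Every class on $X$ comes from $X_0$. By the specialization sequence, every class on $D$ which is orthogonal to $a$ comes from $D_0$. The pullbacks of these classes restrict to multiples of $1$ on $\PP^{n+1}$ and on $Q$.

The spheres $\{\xi=z_0\xi':\xi'\in S^n\subset\mathbb R^{n+1}\}$ sweep out a submanifold of $\mathcal D'$ which meets the special fiber inside $Q\setminus H$. Its Poincar\'e dual extends $\alpha$. Thus $a$ extends to a class which is zero on $\cY$, and which restricts to a primitive class of square $2$ on $Q$.

In the formula of Theorem \ref{thm:AF} for this degeneration, the variables $s_k$ occur only in the factors $Z_\nu^{\cP/\cH}(\theta+sa)$, with $\theta$ as in Proposition \ref{prop:relative}. We conclude that for every $r$ the series
\begin{equation}\label{equ:root}
Z^{X_r}\Big(\gamma+\sum_{k<r}(p'_k)_{[k]}+sa\Big)
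\end{equation}
is a singlet. Components without twisted markings contribute a factor independent of $s$, which we discard. We likewise discard the components of $Z^{X/D}$ without relative markings.

Fix $\beta$, a monomial in $\gamma$ and a power of $u$. Consider the screening equation for the terms of (\ref{equ:root}) of total weight $D\cdot\beta$ in $p$. It involves finitely many connected invariants, and its coefficients do not depend on $r$. On a connected component of class $\beta'$, the indices $k$ of the twisted markings add up to $D\cdot\beta'$ modulo $r$. For large $r$ this congruence is an equality, so Theorem \ref{thm:TY} applies to every component. Taking the constant term in $r$ gives $E_aZ^{X/D}=0$. \qed

\section{Proof of Theorem \ref{thm:virasoro}}\label{sec:proof2}

In this section $p_k\in V$. After rescaling the $p_k$ we may set $u=1$. Let $S(V)$ be the space of polynomials in $p_1,p_2,\dots$ which are annihilated by $E_a$ for all $a\in V$ with $(a,a)=2$.

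On polynomials of a given weight, $E_a$ depends polynomially on $a$. So Theorem \ref{thm:screening} and large monodromy imply that the coefficients of $Z^{X/D}$, as polynomials in $p^V$, lie in $S(V)$. We must show that the $g_\rho$ form a basis of $S(V)$, and that they remain independent on the line spanned by a root.

The first lemma uses the classical relation between Grunsky coefficients and Faber polynomials, which is familiar from the dispersionless KP hierarchy \cite{Te}.

\begin{lem}\label{lem:faber}
Every $g_\rho$ lies in $S(V)$.
\end{lem}

\begin{proof}
Put $f(z)=z-\sum_{k\geq2}b_kz^{1-k}$. The right side of (\ref{equ:grunsky}) is $\log\frac{f(z)-f(w)}{z-w}$. Define the Faber polynomials $\Phi_k$ by
$$\log\frac{f(w)-y}{w}=-\sum_{k\geq1}\Phi_k(y)\frac{w^{-k}}k .$$
Substituting $y=f(z)$ here, and $w=z$ in (\ref{equ:grunsky}), we get
$$\frac{z^k}k-\sum_lB_{kl}z^{-l}=\frac{\Phi_k(f(z))}k,\qquad \sum_{k,l}B_{kl}z^{-k-l}=\log f'(z).$$
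The second exponential in $E_a$ is the shift $p_k\mapsto p_k-z^{-k}a$. Using $(a,a)=2$, we find
$$E_aG=G\cdot\Res_z\ f'(z)\exp\Big(\sum_k(p_k,a)\frac{\Phi_k(f(z))}k\Big).$$
Each coefficient of the series under the residue is the derivative of a polynomial in $f(z)$. So the residue is zero.
\end{proof}

By the \textbf{leading part} of a polynomial we mean its homogeneous part of highest degree in the $p_k$. Put
$$Y_d=\sum_{k+l=d}(p_k,p_l),\qquad d\geq2 .$$
We have $B_{kl}=b_{k+l}$ modulo products of the $b_i$. So the leading part of $g_\rho$ is a nonzero multiple of $\prod_iY_{\rho_i}$. The $Y_d$ are algebraically independent, even on a line $p_k=s_ka$ with $(a,a)=2$, because $Y_d$ is the first of them to involve $s_{d-1}$. Hence the $g_\rho$ are linearly independent on every such line.

\begin{lem}\label{lem:rank one}
If $\dim V=1$, the $g_\rho$ form a basis of $\ker E_a$.
\end{lem}

\begin{proof}
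In the Frenkel-Kac realization of the basic representation of $\widehat{\mathfrak{sl}}_2$ \cite{FK}, the part of energy $d$ is a finite dimensional $\mathfrak{sl}_2$-module. Its $\mathfrak{sl}_2$-weight spaces for $0$ and $2$ are the polynomials of weights $d$ and $d-1$, and $E_a$ is the raising operator between them. So $E_a$ is surjective. Its kernel in weight $d$ has dimension $P(d)-P(d-1)$, where $P$ counts partitions. This is the number of partitions of $d$ with no part equal to $1$.
\end{proof}

\begin{lem}\label{lem:restriction}
Let $\dim V\geq2$ and $(a,a)=2$. Restriction to $a^\perp\subset V$ is an injection $S(V)\to S(a^\perp)$.
\end{lem}

\begin{proof}
Restriction commutes with $E_{a'}$ for $a'\in a^\perp$, so the map is well defined. Write $p_k=p_k'+s_ka$ with $p_k'\in a^\perp$. By Lemma \ref{lem:rank one}, each $\varphi\in S(V)$ has the form $\sum_\rho\varphi_\rho(p')g_\rho(sa)$. This has two consequences. First, $\varphi$ is invariant under the reflection in $a$. As this holds for all $a$, it is $O(V)$-invariant. Second, its leading part is a polynomial in $p'$ and the $Y_d(sa)$.

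Suppose that $\varphi\neq0$ vanishes at $s=0$. Its leading part is also $O(V)$-invariant and vanishes at $s=0$. Let $F$ be the part of this leading part which has the lowest degree in $s$. This degree is positive, and $F$ is again a polynomial in $p'$ and the $Y_d(sa)$.

Choose $a'\in a^\perp$ with $(a',a')=2$, and let $x_k$ be the coordinate of $p_k$ along $a'$. The leading part is annihilated by the rotation $\sum_k(x_k\partial/\partial s_k-s_k\partial/\partial x_k)$. The terms of lowest degree in $s$ give $\sum_kx_k\,\partial F/\partial s_k=0$. Thus $F$ is invariant under the translations
$$s_k\mapsto s_k+\epsilon x_k\quad(k\geq1).$$
A polynomial which is invariant under these translations and divisible by $s_1$ is zero, as we see by taking $\epsilon=-s_1/x_1$.

Let $Y_{l+1}$ be the last of the $Y_d$ which occurs in $F$. If $l=1$, then $F$ is divisible by $s_1$, which is a contradiction. If $l\geq2$, then $s_l$ enters $F$ only through the term $4s_1s_l$ of $Y_{l+1}(sa)$. The coefficient of the highest power of $s_l$ in $F$ is then nonzero, divisible by $s_1$, and invariant under the translations. This is again a contradiction.
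\end{proof}

By Lemma \ref{lem:restriction} and induction, the dimension of $S(V)$ in each weight is at most its dimension for $\dim V=1$. By Lemma \ref{lem:rank one}, this is the number of the $g_\rho$ of that weight. The $g_\rho$ are independent and lie in $S(V)$, so they form a basis. We have already seen that they are independent on the line of a root. \qed

\begin{rem}\label{rem:virasoro}
The Fock space of $V$ carries the standard Virasoro action of central charge $N$. This action commutes with $E_a$ when $(a,a)=2$, because $E_a$ is the zero mode of a primary field of conformal weight one. So the submodule generated by $1$ lies in $S(V)$. The vectors $L_{-\rho_1}L_{-\rho_2}\cdots1$ have leading parts proportional to $\prod_iY_{\rho_i}$, so this submodule is all of $S(V)$.
\end{rem}

\appendix
\section{Proof of the gluing theorem}\label{app:gluing}

The Fock space pairing is the tensor product of the pairings for $V$ and $V^\perp$. By the gluing formula and Theorem \ref{thm:virasoro}, the first formula of Theorem \ref{thm:gluing} holds with $W_{\rho\sigma}=\langle g_\rho,g_\sigma\rangle$. The generating series of these numbers is $\langle G(b),G(b')\rangle$.

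In an orthonormal basis of $V$, this series is the $N$-th power of its value for $N=1$. For $N=1$, put $x_k=p_k/(u\sqrt k)$, so that $x_k$ is adjoint to $\partial/\partial x_k$. Then
$$G(b)=e^{x^tAx/2},\qquad A=K^{1/2}B(b)K^{1/2},$$
and similarly for $b'$. By Wick's theorem, the logarithm of the pairing is a sum over connected contractions. These are cycles which alternate between $A$ and $A'$, and a cycle with $j$ copies of each has $2j$ symmetries. Therefore
$$\langle G(b),G(b')\rangle=\exp\sum_{j\geq1}\frac{\operatorname{tr}(AA')^j}{2j}=\det\big(1-KB(b)\,KB(b')\big)^{-1/2}.$$
This proves the theorem. \qed

\medskip
For example, $W_{2,2}=N/2$ and $W_{3,3}=2N$. In weight $4$, in the basis $(4),(2,2)$,
$$W=\begin{pmatrix}5N&-N\\-N&N(N+6)/8\end{pmatrix}.$$
Its determinant $N^2(5N+22)/8$ is proportional to the Kac determinant of the vacuum module, in agreement with Remark \ref{rem:virasoro}.

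\section{Some special cases}\label{app:special}

We first consider finite monodromy. This includes Lefschetz fibrations in del Pezzo surfaces, the closest relatives of $\PP^2$-bundles which have singular fibers.

\begin{thm}
Suppose that $V\subset H^n(D)$ is spanned by roots of $(X,D)$ which form a root system of type $ADE$. Let $\mathfrak g$ be its Lie algebra, with fundamental degrees $d_1,\dots,d_N$. Then the coefficients of $Z^{X/D}$, as polynomials in $p^V$, are $\mathfrak g$-invariant vectors of the basic representation of $\widehat{\mathfrak g}$. The space of such vectors has graded dimension
$$\prod_{i=1}^N\prod_{k\geq d_i}\frac1{1-y^k}.$$
\end{thm}

\begin{proof}
The Fock space of $V$ is the zero weight space of the basic representation, and the root vectors of $\mathfrak g$ act on it by the operators $\pm E_a$ \cite{FK}. So invariance is Theorem \ref{thm:screening}.

The weight space of an element $\mu$ of the root lattice has graded dimension $y^{(\mu,\mu)/2}\prod_k(1-y^k)^{-N}$. The multiplicity of the trivial representation is the alternating sum of these series over $\mu=\varrho-w\varrho$, where $\varrho$ is the Weyl vector and $w$ runs over the Weyl group. For these $\mu$ we have $(\mu,\mu)/2=(\varrho,\mu)$. By the Weyl denominator formula, the sum is
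$$\prod_{a>0}\big(1-y^{\operatorname{ht}a}\big)\prod_k(1-y^k)^{-N}.$$
The number of positive roots of height $k$ is the number of $i$ with $d_i>k$, and the formula follows.
\end{proof}

In genus zero, the screening equation determines all invariants with two vanishing insertions from those in which one contact is transverse.

\begin{thm}
Let $a$ be a root. Let $F_{kl}(\gamma,p')$ be the series of connected genus $0$ invariants of $(X,D)$ with relative conditions $(k,a)$ and $(l,a)$, any descendants $\gamma$, and any further conditions $p'$ orthogonal to $a$. Then
$$\frac12\sum_{k,l\geq1}F_{kl}\,z^{-k}w^{-l}=\log\Big(1+\frac12\sum_{k,l\geq1}F_{1,k+l-1}\,z^{-k}w^{-l}\Big).$$
\end{thm}

\begin{proof}
The quotient $Z^{X/D}(\gamma,p'+usa)/Z^{X/D}(\gamma,p')$ is even in $s$. So it is a power series in $u$, with constant term $\exp(\frac12\sum F_{kl}s_ks_l)$. By Theorem \ref{thm:screening}, this term is annihilated by $E$ with $u=1$. By Lemma \ref{lem:faber}, so is $\exp(\sum B_{kl}s_ks_l)$, where we put $b_d=F_{1,d-1}/2$.

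If the two series differ, let $d$ be the lowest weight in which they do. In this weight their difference is a quadratic form in $\ker E$. By Lemma \ref{lem:rank one} it is a multiple of $Y_d$. Its coefficient of $s_1s_{d-1}$ is zero, since $B_{1,d-1}=b_d$. So it vanishes, which is a contradiction.
\end{proof}

Finally, on the line $p_k=s_ka$ the two polynomials of weight $4$ are
$$g_{(4)}=\frac{2s_1s_3+s_2^2}{u^2},\qquad g_{(2,2)}=\frac{s_1^4}{2u^4}-\frac{s_2^2}{2u^2}.$$
Both are annihilated by $\partial_{s_1}\partial_{s_3}-\partial_{s_2}^2-\frac{u^2}{12}\partial_{s_1}^4$, and this proves (\ref{equ:first}).

\begin{rem}
Equation (\ref{equ:first}) can be checked classically for degree $2$ curves through two points in $\PP^3$, relative to a quadric surface. Here $\alpha$ is the difference of the two rulings.

Lines through a point define a reflection of the quadric which sends $\alpha$ to $-\alpha$, and this gives the invariant $2$. The bracket on the right side of (\ref{equ:first}) counts pairs of lines, and it equals $\binom42\cdot2\cdot2=24$.

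For conics, write the quadric as $xy=1-z^2$, so that the planes through the two points are $z=\text{const}$. A conic through the points meets the quadric in four points with $x_1x_2x_3x_4=\kappa(1-z^2)^2$, for a fixed $\kappa$. Contact $(2,2)$ gives the graphs of two reflections, and the invariant $4$. Contact $(3,1)$ gives the map $(v,w)\mapsto(\kappa v^{-1}w^{-2},\kappa v^{-2}w^{-1})$ in the coordinates $v=x/(1-z)$ and $w=x/(1+z)$ of the rulings. It sends $\alpha$ to $-\alpha$, and gives the invariant $2$. Indeed $2-4=-24/12$.
\end{rem}

\end{document}
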